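\documentclass[10pt,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Non-uniqueness of finite energy solutions for the supercritical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the nonlinear Schr\"odinger equation on $\R^d$, $d\ge2$, with an odd power nonlinearity of either sign, has non-unique solutions in $C_tH^s$ for every $s\ge0$ below the scaling exponent. One compactly supported datum, arbitrarily small in $H^s$, gives rise to a continuum of global solutions. All of them are smooth for positive time and are strong limits of classical solutions. In particular, finite energy solutions of the defocusing energy-supercritical equation are not unique, even among those that conserve mass and energy. The data for which local uniqueness fails are dense in $H^s$.
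\end{abstract}

\noindent
{\it $2020$ Mathematics Subject Classification{\rm :}} Primary 35Q55; Secondary 35A02, 35C20.

\noindent
{\it Key words and phrases{\rm :}} nonlinear Schr\"odinger equation; weak solutions; non-uniqueness; resonance.

\section{Introduction}

This paper concerns uniqueness for the Cauchy problem
\begin{gather}
i\partial_tu+\tfrac12\Delta u=\mu|u|^{p-1}u,\quad (t,x)\in[0,T)\times\R^d,\label{nls}\\
u(0,x)=u_0(x),\quad x\in\R^d,\label{data}
\end{gather}
where $d\ge2$, $p\ge3$ is an odd integer, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). A solution is a function $u\in C([0,T);L^2)\cap L^p_{\rm loc}([0,T)\times\R^d)$ that satisfies \eqref{data} and satisfies \eqref{nls} in distributions. Classical solutions conserve the mass and the energy,
\[
M[u]=\int|u|^2\,dx,\qquad E[u]=\int\Big(\frac14|\nabla u|^2+\frac{\mu}{p+1}|u|^{p+1}\Big)dx.
\]
The symmetry $u\mapsto\lambda^{2/(p-1)}u(\lambda^2t,\lambda x)$ singles out the exponent
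\[
s_c=\frac d2-\frac2{p-1}.
\]

Cazenave and Weissler \cite{cw1} proved local well-posedness in $H^s$ for $s\ge s_c$. Kato \cite{ka} showed that uniqueness holds in the whole class $C_tH^s$ when $s>s_c\ge1$; for lower regularities see \cite{wt}. In the defocusing case, a compactness argument gives a global weak solution with $E[u(t)]\le E[u_0]$ for every $p$ and every $u_0\in H^1\cap L^{p+1}$. This solution is unique if $s_c<1$; see Ginibre and Velo \cite{gv} and the book \cite{ca}. To our knowledge, its uniqueness in the energy-supercritical range $s_c>1$ has remained open.

The known negative results below $s_c$ concern continuity and regularity. Christ, Colliander and Tao \cite{cct} proved norm inflation, Alazard and Carles \cite{ac} proved loss of regularity, and Camps and Gassot \cite{cg} found dense sets of data whose regularizations exhibit norm inflation. Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs} constructed blow-up for some defocusing supercritical equations. None of these works produces two solutions with the same datum. Non-uniqueness is known for very rough generalized solutions of the cubic equation on the circle; see Christ \cite{ch} and the recent paper of Peng \cite{pe}.

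Our main result is that uniqueness fails as soon as $s<s_c$.

\begin{theorem}[non-uniqueness of solutions]\label{main}
Let $d\ge2$, let $p\ge3$ be odd, and let $\mu=\pm1$ and $0\le s<s_c$. There are a compactly supported $u_0\in H^s$, smooth outside the origin and of arbitrarily small $H^s$ norm, and solutions $u^\kappa$, $\kappa\in[0,1]$, of \eqref{nls}--\eqref{data} on $[0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] $u^\kappa\in C([0,\infty);H^s)\cap C^\infty((0,\infty)\times\R^d)$, and $\|u^\kappa(t)\|_{L^\infty}\le Ct^{-1/(p-1)}$.
\item[(ii)] If $\kappa\ne\kappa'$, then $u^\kappa(t)\ne u^{\kappa'}(t)$ for every $t>0$.
\item[(iii)] On each compact interval $[0,T']$, $u^\kappa$ is a limit in $C([0,T'];H^s)$ of Schwartz class solutions with data in $C_0^\infty$.
\end{itemize}
\end{theorem}

If $s_c>1$, then also $s_c>\frac{d(p-1)}{2(p+1)}$, so $H^s\hookrightarrow H^1\cap L^{p+1}$ for $s$ close to $s_c$. The conservation laws pass to the limit in (iii), and the question above has a negative answer.

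\begin{corollary}[finite energy solutions]
Let $\mu=1$, $d\ge3$, and let $p>1+4/(d-2)$ be odd. There are data of arbitrarily small mass and energy for which \eqref{nls}--\eqref{data} has a continuum of solutions in $C([0,\infty);H^1\cap L^{p+1})$. These solutions are smooth for $t>0$ and conserve mass and energy.
\end{corollary}

\begin{remark}
The corollary covers $p=7,9,\dots$ in $\R^3$ and the cubic equation for $d\ge5$. Theorem \ref{main} also applies in $\R^3$ to the cubic equation for $s<1/2$ and to the quintic equation for $s<1$. By Kato's theorem, the threshold $s_c$ cannot be raised when $s_c\ge1$. We do not treat $d=1$, the endpoint $s=s_c$, or powers that are not odd integers.
\end{remark}

The phenomenon occurs near every datum.

\begin{theorem}[density]\label{dense}
Under the assumptions of Theorem \ref{main}, there is a dense set of $u_0\in H^s$ for which \eqref{nls}--\eqref{data} has solutions $u^\kappa$, $\kappa\in[0,1]$, on some interval $[0,T)$, satisfying {\rm(i)--(iii)} on that interval.
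\end{theorem}

One part of our argument parallels the idea by which Takaoka \cite{ta} obtained a priori estimates for the periodic derivative NLS below its well-posedness threshold. The nonresonant part of the nonlinearity is removed by dividing by the resonance function. The resonant part is too large to be a perturbation, but it only rotates phases and so does not affect the size of the solution. Here the same structure appears for an infinite family of wave packets, called pumps, which collide in pairs at times $t_j\to0$. However strong the pumps are, their moduli are transported freely to leading order, and $\|u(t)\|_{L^\infty}^{p-1}\le C/t$.

The new step is to use the collisions as a chain of amplifiers. A small packet, called a signal, enters a collision and creates a slower signal, which travels to the next collision. If the pumps are strong, a nonzero signal can emerge from $t=0$ with zero initial value. It appears as a free parameter in an expansion whose error vanishes to high order at $t=0$. The bound $C/t$ then allows us to remove the error without changing the datum.

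Several ingredients come from earlier work. The expansion is that of weakly nonlinear geometric optics \cite{jmr,cds}. Chains of resonant rectangles were used in \cite{ckstt}, and outgoing quadratic phases were used in \cite{cw2} to produce large global solutions. The passage from instability in similarity variables to non-uniqueness comes from fluid mechanics \cite{js,vi,abc}; see also \cite{cp} for a construction on a lacunary sequence of scales. The spectral argument in Lemma \ref{spec} is of the type used in \cite{he}.

Section \ref{s2} collects notation and two preliminary lemmas. Section \ref{s3} describes the packets and their resonances. Sections \ref{s4} and \ref{s5} solve the transport equations for pumps and for signals. Section \ref{s6} constructs approximate solutions and estimates the remainder. Theorems \ref{main} and \ref{dense} are proved in Sections \ref{s7} and \ref{s8}.

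\section{Notation and preliminary results}\label{s2}

\subsection{Notation}

Put $F(u)=|u|^{p-1}u$. For $0<h\le1$ let
\[
P_h(u)=i\partial_tu+\tfrac h2\Delta u-\mu F(u).
\]
If $P_h(u)=0$, then $u(t,\sqrt h\,x)$ solves \eqref{nls}. We work with $P_h$, and $h$ will eventually be a fixed small number. Through Section \ref{s6}, implicit constants are independent of $h$, of $t$, and of the level $j$ introduced below.

We use the time weights
\[
q(t)=\frac{t}{1+t},\qquad \beta(t)=\frac{q'(t)}{q(t)}=\frac1{t(1+t)}.
\]
With $J=x+iht\nabla$, define the time-dependent norms
\[
\|f\|_{Z^n}=\sum_{|\alpha|\le n}\|J^\alpha f\|_{L^2},\qquad
\|f\|_{W^n}=\sum_{|\alpha|\le n}\|J^\alpha f\|_{L^\infty},
\]
and set $n_0=d+2$. Since $J=e^{iht\Delta/2}xe^{-iht\Delta/2}$, the free evolution preserves each $\|J^\alpha f\|_{L^2}$. We write $\one=(1,\dots,1)\in\R^d$ and $Y=[0.99,1.01]$. Note that $d(p-1)/2\ge2$.

\subsection{Product estimates}

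\begin{lemma}\label{prod}
Let $t>0$, $D=F(U+r)-F(U)$ and $b=\|U\|_{L^\infty}+\|r\|_{L^\infty}$. Then
\begin{align}
\|r\|_{W^{n'}}&\lesssim(ht)^{-d/2}\|r\|_{Z^n}\quad(n>n'+d/2),\label{p1}\\
\|D\|_{Z^n}&\lesssim(\|U\|_{W^n}+\|r\|_{L^\infty})^{p-1}\|r\|_{Z^n},\label{p2}\\
\|D\|_{H^s}&\lesssim b^{p-1}\|r\|_{H^s}+b^{p-2}\|U\|_{H^s}\|r\|_{L^\infty}.\label{p3}
\end{align}
Moreover, for $|\alpha|=n>n_0$,
\begin{equation}\label{p4}
\|J^\alpha D\|_{L^2}\le p\,b^{p-1}\|J^\alpha r\|_{L^2}
+C_n\big(\|U\|_{W^n}+(ht)^{-d/2}\|r\|_{Z^{n-1}}\big)^{p-1}\|r\|_{Z^{n-1}}.
\end{equation}
\end{lemma}

\begin{proof}
The map $f\mapsto e^{-iht|z|^2/2}f(htz)$ commutes with $F$, turns $J$ into $i\nabla_z$, and multiplies $L^2$ norms by $(ht)^{-d/2}$. Every monomial of $D$ contains $r$ or $\bar r$. So \eqref{p1} and \eqref{p2} are the Sobolev and Moser inequalities. The estimate \eqref{p3} follows from $\|fg\|_{H^s}\lesssim\|f\|_{L^\infty}\|g\|_{H^s}+\|f\|_{H^s}\|g\|_{L^\infty}$.

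For \eqref{p4}, the terms in the Leibniz formula with $n$ derivatives on one factor $r$ or $\bar r$ add up to $F'(U+r)\partial^\alpha r$. In every other term, put the most differentiated factor $r$ or $\bar r$ in $L^2$. The remaining such factors have at most $n/2<n-1-d/2$ derivatives, and \eqref{p1} applies to them.
\end{proof}

\subsection{A spectral lemma}

Let $X_n$ be the real Banach space of $g\in C^n(\R^d;\mathbb C)$ supported in $Y^d$, with norm $\|g\|_n=\max_{|\alpha|\le n}\|\partial^\alpha g\|_{L^\infty}$. Let $X_\infty=\bigcap_nX_n$.

\begin{lemma}\label{spec}
Let $\cA$ be a real-linear operator, bounded on every $X_n$, such that
\begin{equation}\label{LY}
\|\cA g\|_n\le C2^{-n}\|g\|_n+C_n\|g\|_{n-1}\quad(n\ge1),
\end{equation}
with $C$ independent of $n$. Suppose that $\|\cA^kg\|_0\ge\sigma^k$ for some $g\in X_\infty$, some $\sigma>1$ and all $k\ge0$. Then there is $\Lambda\ge\sigma$ such that
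\begin{itemize}
\item[(i)] $\cA$ has spectral radius $\Lambda$ on $X_n$ for all large $n$;
\item[(ii)] there are $g_j\in X_\infty$, $j\ge0$, with $g_j=\cA g_{j+1}$ and $\|g_j\|_n\sim_n\Lambda^{-j}$ for all $n\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following consequence of Nussbaum's formula \cite{nu}. If a bounded operator on a complex Banach space maps the unit ball into a finite union of balls of radius $\rho$, then its spectrum in $\{|z|>\rho\}$ consists of isolated eigenvalues of finite algebraic multiplicity.

The embedding $X_n\subset X_{n-1}$ is compact. By \eqref{LY}, the complexification of $\cA$ on $X_n$ therefore has this property with $\rho=1$ when $n$ is large. Its spectral radius is at least $\sigma$. Hence the sum $E_n$ of its generalized eigenspaces for $|z|\ge\sigma$ is nonzero and finite-dimensional. Since $E_{n+1}\subset E_n$, these spaces coincide for large $n$, and then consist of smooth functions. This proves (i).

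Take an eigenvector whose eigenvalue has the maximal modulus $\Lambda$. Its two real components span an invariant subspace of $X_\infty$ on which $\Lambda^{-1}\cA$ is similar to an orthogonal map. Choose $g_0\ne0$ in this subspace and put $g_j=\cA^{-j}g_0$ there.
\end{proof}

\section{A resonant decomposition}\label{s3}

\subsection{Beams}

Since $s<s_c$, we can fix $\epsilon>0$ with $(1+\epsilon)s+\frac{2+\epsilon}{p-1}<\frac d2$. Fix $A\ge100$ with $A^\epsilon\ge100$, and put
\[
B=A^{1+\epsilon},\qquad \sigma=B/A\ge100,\qquad t_j=A^{-j}B^{-j-1}\quad(j\ge0).
\]
Our choice of $\epsilon$ means that
\begin{equation}\label{theta}
\theta:=B^s(AB)^{1/(p-1)}A^{-d/2}<1.
\end{equation}

For $t\ge0$ and $z\in\R$ define
\[
\varphi_j(t,z)=\frac{(z-A^{-j})^2}{2(t+t_j)},\qquad y_j=B^{-j}\partial_z\varphi_j,\qquad \cT_j=\{(t,z)\mid t\ge0,\ y_j\in Y\}.
\]
Then $\partial_t\varphi_j+\frac12(\partial_z\varphi_j)^2=0$. The tube $\cT_j$ is the union of the rays $z=A^{-j}+yB^j(t+t_j)$ with label $y\in Y$. The dilation
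\begin{equation}\label{dil}
(t,z)\mapsto(ABt,Az)
\end{equation}
maps $\cT_{j+1}$ onto $\cT_j$ and preserves labels. For $j>k$, the ray of $\cT_j$ with label $y$ crosses the ray of $\cT_k$ with label $y'$ at the time
\begin{equation}\label{cross}
t=\frac{A^{-k}(1+y'/B)-A^{-j}(1+y/B)}{yB^j-y'B^k}\in[0.9,1.1]\,A^{-k}B^{-j}.
\end{equation}
In particular, $(y_j,y_k)$ is a diffeomorphism from $\cT_j\cap\cT_k$ onto $Y^2$.

A \emph{beam} is a pair $\nu=(j,k)$ of nonnegative integers with $|j-k|\le1$. It is a \emph{pump} if $j\ne k$ and a \emph{signal} if $j=k$. Its phase and label are
\[
\Phi_\nu=\varphi_j(t,x_1)+\sum_{e=2}^d\varphi_k(t,x_e),\qquad
y_\nu=\big(y_j(t,x_1),y_k(t,x_2),\dots,y_k(t,x_d)\big).
\]
Its tube is $\cT_\nu=\{t\ge0,\ y_\nu\in Y^d\}$ for a pump, and $\cT_\nu=\{t\ge t_j/2,\ y_\nu\in Y^d\}$ for the signal $(j,j)$.

A \emph{cluster} is one of the following sets of beams, listed with its time window:
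\begin{itemize}
\item[(a)] $\{j,j+1\}\times\{j,j+1\}$ with $j\ge0$, and window $[0.9,1.1]\,t_j$;
\item[(b)] $\{j\}\times\{j-1,j+1\}$ or $\{j-1,j+1\}\times\{j\}$ with $j\ge1$, and window $[0.9,1.1]\,At_j$.
\end{itemize}
Each cluster contains exactly two pumps.

\begin{lemma}\label{geom}
If $(t,x)$ lies in the tubes of at least two beams, then all beams whose tubes contain $(t,x)$ belong to one cluster, and $t$ lies in its window.
\end{lemma}

\begin{proof}
Consider two such beams $(j,k)\ne(j',k')$. If $j=j'$, then $k,k'\in\{j-1,j,j+1\}$. The two beams lie in a cluster, and \eqref{cross} gives the window. The case $k=k'$ is the same.

Otherwise \eqref{cross} applies both to $\{j,j'\}$ and to $\{k,k'\}$. The centers of the two time intervals have ratio $A^aB^b$ with $a,b\in\{-1,0,1\}$. As $A\ge100$ and $B/A\ge100$, we must have $a=b=0$, that is, $\{j,j'\}=\{k,k'\}$. If $|j-j'|=1$, we are in case (a). If, say, $j'\ge j+2$, then both beams are signals and $t\le1.1A^{-j}B^{-j-2}<t_j/2$. This is excluded by the definition of $\cT_{(j,j)}$.

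Finally, different clusters have disjoint windows, except for the two clusters (b) with the same $j$, which have no beam in common. So all pairs of beams present at $(t,x)$ lie in the same cluster.
\end{proof}

\subsection{Resonant and nonresonant modes}

A \emph{mode} is a pair $m=(m',m'')$ of integer sequences indexed by $j\ge0$, each with sum $1$, such that $\supp m'\times\supp m''$ is contained in a cluster. Put
\[
\Phi_m=\sum_jm'_j\varphi_j(t,x_1)+\sum_km''_k\sum_{e=2}^d\varphi_k(t,x_e),\qquad
\cT_m=\bigcap_{\nu\in\supp m'\times\supp m''}\cT_\nu.
\]
We identify beams with the modes for which both supports are single points. The other modes are called \emph{harmonics}. The \emph{level} of $m$ is the least element of $\supp m'\cup\supp m''$, and its \emph{parity} is that of $\sum_jj(m'_j+m''_j)$. Pumps are odd and signals are even. We have
\begin{equation}\label{wkb}
\big(i\partial_t+\tfrac h2\Delta\big)(ae^{i\Phi_m/h})=\big(-h^{-1}\Omega_ma+i\cD_ma+\tfrac h2\Delta a\big)e^{i\Phi_m/h},
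\end{equation}
where the resonance function and the transport operator are
\[
\Omega_m=\partial_t\Phi_m+\tfrac12|\nabla\Phi_m|^2,\qquad \cD_m=\partial_t+\nabla\Phi_m\cdot\nabla+\tfrac12\Delta\Phi_m.
\]

\begin{lemma}\label{modes}
\begin{itemize}
\item[(i)] If $\cT_{m_1}\cap\dots\cap\cT_{m_p}\ne\emptyset$, then $m=m_1-m_2+\dots+m_p$ is a mode and $\cT_m$ contains this intersection. The levels of $m,m_1,\dots,m_p$ differ by at most $2$. If $m_1,\dots,m_p$ are odd, so is $m$.
\item[(ii)] If $m$ is a beam, then $\Omega_m=0$. If $m$ is a harmonic of level $j$, then $t\sim t_j$ and $\Omega_m\ge B^{2j}$ on $\cT_m$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is clear if all the modes are the same beam. Otherwise, by Lemma \ref{geom}, they are supported in one cluster, and hence so is $m$. Each index in $\supp m'$ occurs in the support of one of $m_1',\dots,m_p'$, and likewise for $m''$. This gives the conditions on labels that define $\cT_m$. The time restriction for signals holds throughout the window of the cluster. The assertion on parity holds because $p$ is odd.

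For (ii), the function $\psi=(1-n)\varphi_j+n\varphi_k$ satisfies
\[
\partial_t\psi+\tfrac12(\partial_z\psi)^2=\tfrac12n(n-1)(B^jy_j-B^ky_k)^2.
\]
Thus $\Omega_m$ is a sum of $d$ nonnegative terms, all of which vanish for a beam. For a harmonic, at least one term has $n\notin\{0,1\}$, and the corresponding variable lies in $\cT_j\cap\cT_k$ with $j\ne k$. The lower bound follows, and Lemma \ref{geom} locates $t$.
\end{proof}

A \emph{family} $a=(a_m)$ consists of functions $a_m\in C^\infty([0,\infty)\times\R^d)$ supported in $\cT_m$, such that the entries of those $m$ with $a_m\ne0$ are bounded. It has a bounded number of nonzero components at each level and at each point. Write
\[
[a]=\sum_ma_me^{i\Phi_m/h},\qquad
\cN(a^1,\dots,a^p)_m=\sum_{m_1-m_2+\dots+m_p=m}a^1_{m_1}\overline{a^2_{m_2}}\cdots a^p_{m_p}.
\]
The first sum is locally finite for $t>0$, since $x_1\ge0.99B^jt$ on tubes of level $j$. By Lemma \ref{modes}, $\cN(a^1,\dots,a^p)$ is a family, and $F([a])=[\cN(a,\dots,a)]$. Its beam components form the resonant part of the nonlinearity, and its harmonic components form the nonresonant part.

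Suppose that $a$ has only pump components. Let $\cL$ denote the real-linear derivative at $a$ of the map $b\mapsto\cN(b,\dots,b)$; it preserves parity. Put $I_j=[2t_{j+1},2t_j]$.

\begin{lemma}\label{res}
There are real homogeneous polynomials $G$, $G_1$ of degree $(p-1)/2$, and a homogeneous polynomial $G_2$ of degree $(p-3)/2$ with positive coefficients, such that the following hold.
\begin{itemize}
\item[(i)] The signal components of $\cN(a,\dots,a)$ vanish. For a pump $\nu$,
\[
\cN(a,\dots,a)_\nu=G_\nu a_\nu,\qquad G_\nu=G\Big(|a_\nu|^2,\sum_{\nu'\ne\nu}|a_{\nu'}|^2\Big).
\]
\item[(ii)] Let $b$ have only signal components, denoted $b_j=b_{(j,j)}$. For $t\in I_j$,
\[
(\cL b)_{(j,j)}=V_jb_j+\Gamma_j\overline{b_{j+1}},\qquad
(\cL b)_{(j+1,j+1)}=V_jb_{j+1}+\Gamma_j\overline{b_j},
\]
where, with $a_+=a_{(j+1,j)}$ and $a_-=a_{(j,j+1)}$,
\[
V_j=G_1(|a_+|^2,|a_-|^2),\qquad \Gamma_j=a_+a_-G_2(|a_+|^2,|a_-|^2).
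\]
The other beam components of $\cL b$ vanish on $I_j$, and all of them vanish for $t\ge2t_0$.
\end{itemize}
\end{lemma}

\begin{proof}
At most two pumps $\nu,\nu'$ are present at any point. They generate the modes $\nu+n(\nu'-\nu)$, which are beams only for $n=0,1$. The binomial expansion of $F$ gives (i).

A signal meets a pump only in a cluster (a). There we expand
\[
F'(u)w=\tfrac{p+1}2|u|^{p-1}w+\tfrac{p-1}2|u|^{p-3}u^2\bar w,\qquad u=[a],\quad w=[b].
\]
Identify the beams $(j,j)$, $(j+1,j)$, $(j,j+1)$, $(j+1,j+1)$ with the points $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$ of $\mathbb Z^2$. From a signal $\nu$, the first term generates $\nu+n(1,-1)$ and the second generates $(1,1)-\nu+n(1,-1)$. These are beams only for $n=0$. The binomial expansion gives the stated coefficients.
\end{proof}

\section{Transport estimates I}\label{s4}

\subsection{Multilinear estimates}

For an integer $l\ge0$, let $\cS^l$ be the class of families such that, for modes $m$ of level $j$ and all $\alpha_0,\alpha$,
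\begin{equation}\label{symb}
|\partial_t^{\alpha_0}\partial_x^\alpha a_m|\le C_{\alpha_0,\alpha}\,
\frac{\sigma^{-lj}\,t_j^{-1/(p-1)}(1+t/t_j)^{-d/2}}{(t+t_j)^{\alpha_0}\,(B^j(t+t_j))^{|\alpha|}},
\end{equation}
and $\partial_t^{\alpha_0}a_m|_{t=0}=0$ for $\alpha_0<l$. The class $\cF^l$ of source terms is defined in the same way, with the extra factor $t_j^{-1}(1+t/t_j)^{-2}$ in \eqref{symb}, and with vanishing at $t=0$ required for $\alpha_0<l-1$. Both classes decrease as $l$ increases.

\begin{lemma}\label{calc}
\begin{itemize}
\item[(i)] $\cN$ maps $\cS^{l_1}\times\dots\times\cS^{l_p}$ to $\cF^{l_1+\dots+l_p}$, and $\Delta$ maps $\cS^l$ to $\cF^{l+1}$.
\item[(ii)] On harmonic components, $\cD_m$ maps $\cS^l$ to $\cF^l$, and division by $\Omega_m$ maps $\cF^l$ to $\cS^{l+1}$.
\item[(iii)] On beam components, the solution of $\cD_\nu a_\nu=f_\nu$, $a_\nu|_{t=0}=0$, belongs to $\cS^l$ if $f\in\cF^l$.
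\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{modes}(i), the inequality $d(p-1)/2\ge2$, and the identity $B^{-2j}t_j^{-1}=B\sigma^{-j}$.

For (ii), use the same identity and Lemma \ref{modes}(ii). The bounds for derivatives of the coefficients are uniform in $j$, because the dilation \eqref{dil} reduces them to finitely many modes on compact sets.

For (iii), let $\nu=(j,k)$ and use the coordinates $(t,y_\nu)$. In these coordinates
\begin{equation}\label{weight}
\cD_\nu=w_\nu^{-1}\partial_tw_\nu,\qquad w_\nu=(1+t/t_j)^{1/2}(1+t/t_k)^{(d-1)/2}.
\end{equation}
The condition \eqref{symb} says that all derivatives of $w_\nu a_\nu$ with respect to $(t+t_j)\partial_t$ and $\partial_y$ are $O(\sigma^{-lj}t_j^{-1/(p-1)})$. Now $\int_0^\infty t_j^{-1}(1+t/t_j)^{-2}dt=1$. Integration in $t$ also preserves the support and raises the order of vanishing at $t=0$ by one.
\end{proof}

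\begin{lemma}\label{sum}
If $a\in\cS^0$, then $[a]\in C([0,\infty);H^s)$, and for every $n$
\begin{equation}\label{sum1}
\|[a]\|_{W^n}\lesssim\beta^{1/(p-1)},\qquad \|[a]\|_{Z^n}+h^s\|[a]\|_{H^s}\lesssim1.
\end{equation}
If $f\in\cF^l$ and $\sigma^l\ge(AB)^{2N}$ for an integer $N\ge1$, then
\begin{equation}\label{sum2}
\|[f]\|_{Z^n}+h^s\|[f]\|_{H^s}\lesssim\beta q^{2N}.
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
J(a_me^{i\Phi_m/h})=\big((x-t\nabla\Phi_m)a_m+iht\nabla a_m\big)e^{i\Phi_m/h},
\qquad z-t\partial_z\varphi_j=A^{-j}(1+y_j/B).
\]
So $J$ preserves the classes $\cS^l$ and $\cF^l$, uniformly in $h$, and we may take $n=0$. The first bound in \eqref{sum1} follows from $t_j^{-1}(1+t/t_j)^{-2}\le\beta(t)$.

At time $t$, a component of level $j$ has support of measure $O(A^{-jd}(1+t/t_j)^d)$. Each derivative of $a_me^{i\Phi_m/h}$ costs at most $CB^j/h$. By interpolation and \eqref{theta},
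\[
\|a_m\|_{L^2}+h^s\|a_me^{i\Phi_m/h}\|_{H^s}\lesssim\theta^j.
\]
Hence the series $[a]$ converges in $H^s$, uniformly in time, and \eqref{sum1} holds.

The assumption in \eqref{sum2} implies $l\ge2N$. Taylor's formula at $t=0$ then bounds the contribution of level $j$ by
\[
C\theta^j\sigma^{-lj}t_j^{-1}\min\{(t/t_j)^{2N-1},(t/t_j)^{-2}\}\lesssim\theta^j\min\{t^{2N-1},t^{-2}\}.
\]
Summing over $j$ proves \eqref{sum2}.
\end{proof}

\subsection{The equations for the pumps}

Let $Y'$ be the middle half of $Y$. Fix a real $\chi\in X_\infty$ with $\chi\ge0$ and $\chi=1$ on $(Y')^d$. A constant $K>0$ and a real function $\omega\in C^\infty(Y^2)$ will be chosen in Section \ref{s5}. For a pump $\nu$ of level $j$, put
\[
a^0_\nu=\rho_\nu e^{i\vartheta_\nu},\qquad \rho_\nu=Kt_j^{-1/(p-1)}w_\nu^{-1}\chi(y_\nu),
\]
where $\vartheta_\nu$ solves
\[
(\partial_t+\nabla\Phi_\nu\cdot\nabla)\vartheta_\nu=-\mu G\Big(\rho_\nu^2,\sum_{\nu'\ne\nu}\rho_{\nu'}^2\Big)\quad\text{on }\cT_\nu.
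\]
At $t=0$ we take $\vartheta_{(j,j+1)}=0$, and we take $\vartheta_{(j+1,j)}$ to be $\omega$ evaluated at the first two components of the label. All other components of $a^0$ are zero.

By integration along rays, $\vartheta_\nu$ and its derivatives with respect to $(t+t_j)\partial_t$ and $\partial_y$ are bounded uniformly in $j$. Thus multiplication by $e^{\pm i\vartheta_\nu}$ preserves our classes, and $a^0\in\cS^0$. Since $\cD_\nu\rho_\nu=0$, Lemma \ref{res}(i) gives
\begin{equation}\label{lead}
i\cD_\nu a^0_\nu=\mu\,\cN(a^0,\dots,a^0)_\nu\quad\text{for every beam }\nu.
\end{equation}
No smallness of $K$ is needed, because the resonant term changes only the phases.

From now on $\cL$, $V_j$ and $\Gamma_j$ are taken at $a^0$. We have to solve the linearized equation
\begin{equation}\label{lin}
i\cD_\nu b_\nu=\mu(\cL b)_\nu+f_\nu
\end{equation}
for families $b$ with only beam components. By parity, it splits into a system for pumps and a system for signals.

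\begin{proposition}\label{pump}
For every $l\ge1$ and $f\in\cF^l$, the pump system in \eqref{lin} has a solution $b\in\cS^l$, depending real-linearly on $f$.
\end{proposition}

\begin{proof}
Write $b_\nu=e^{i\vartheta_\nu}(\xi_\nu+i\eta_\nu)$ with $\xi_\nu,\eta_\nu$ real. Differentiating the formula in Lemma \ref{res}(i), we find that \eqref{lin} becomes
\begin{align*}
\cD_\nu\xi_\nu&=\operatorname{Im}(e^{-i\vartheta_\nu}f_\nu),\\
-\cD_\nu\eta_\nu&=\operatorname{Re}(e^{-i\vartheta_\nu}f_\nu)
+2\mu\rho_\nu\Big(\partial_1G\,\rho_\nu\xi_\nu+\partial_2G\sum_{\nu'\ne\nu}\rho_{\nu'}\xi_{\nu'}\Big).
\end{align*}
Lemma \ref{calc}(iii) solves the first line with $\xi\in\cS^l$. The right-hand side of the second line is then in $\cF^l$, as in Lemma \ref{calc}(i). A second application of Lemma \ref{calc}(iii) gives $\eta\in\cS^l$.
\end{proof}

\section{Transport estimates II}\label{s5}

We now turn to the signals, which are the source of non-uniqueness.

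\begin{proposition}\label{signal}
One can choose $K$ and $\omega$ so that the following hold for some $\Lambda\ge\sigma$.
\begin{itemize}
\item[(i)] If $\sigma^l>\Lambda$ and $f\in\cF^l$, the signal system in \eqref{lin} has a solution $b\in\cS^l$, depending real-linearly on $f$.
\item[(ii)] The signal system with $f=0$ has a solution $b^*$ which belongs to $\cS^l$ whenever $\sigma^l\le\Lambda$, and
\begin{equation}\label{size}
\|b^*_j(2t_j)\|_{L^\infty}\sim t_j^{-1/(p-1)}\Lambda^{-j}.
\end{equation}
\end{itemize}
\end{proposition}

Write $\cD_j=\cD_{(j,j)}$ and $f_j=f_{(j,j)}$. By Lemma \ref{res}(ii), the only coupled equations on $I_j$ are
\begin{equation}\label{sys}
\begin{aligned}
i\cD_jb_j&=\mu(V_jb_j+\Gamma_j\overline{b_{j+1}})+f_j,\\
i\cD_{j+1}b_{j+1}&=\mu(V_jb_{j+1}+\Gamma_j\overline{b_j})+f_{j+1}.
\end{aligned}
\end{equation}
Given $g\in X_n$, solve \eqref{sys} along rays with $f=0$ and with data
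\begin{equation}\label{in}
b_j=0,\qquad b_{j+1}=t_{j+1}^{-1/(p-1)}g(y_{(j+1,j+1)})\qquad\text{at }t=2t_{j+1}.
\end{equation}
The coefficient $\Gamma_j$ is supported in $\cT_{(j,j)}\cap\cT_{(j+1,j+1)}$, so each signal stays in its own tube. We may therefore define $\cA g\in X_n$ by
\begin{equation}\label{out}
b_j=t_j^{-1/(p-1)}(\cA g)(y_{(j,j)})\qquad\text{at }t=2t_j.
\end{equation}
The operator $\cA$ is real-linear and bounded on $X_n$.

It is also independent of $j$. Indeed, up to time $2t_j$ the pumps of level $j$ meet only pumps of levels $j$ and $j+1$. Consequently
\[
(V_{j+1},\Gamma_{j+1})(t,x)=AB\,(V_j,\Gamma_j)(ABt,Ax),\qquad t\in I_{j+1},
\]
and the dilation identifies all the systems \eqref{sys}. We take $j=0$ in the next two lemmas.

\begin{lemma}\label{upper}
For any $K$ and $\omega$, the operator $\cA$ satisfies \eqref{LY}.
\end{lemma}

\begin{proof}
Let $|\alpha|=n$. For $2t_1\le t\le t_0/2$ we have $b_0=0$ and $\cD_1b_1=0$. Hence
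\[
\|\partial_x^\alpha b_1(t_0/2)\|_{L^\infty}\le C(Bt_0/2)^{-n}\|g\|_n.
\]
Since $\nabla\Phi_{(k,k)}=(x-A^{-k}\one)/(t+t_k)$, we have
\[
\partial_x^\alpha\cD_k=\Big(\cD_k+\frac n{t+t_k}\Big)\partial_x^\alpha,
\]
and the additional term is a damping term. Apply $\partial_x^\alpha$ to \eqref{sys}. The terms in which a derivative falls on $V_0$ or $\Gamma_0$ are bounded by $C_n\|g\|_{n-1}$. Gronwall's inequality along rays gives
\[
\|\partial_x^\alpha b_0(2t_0)\|_{L^\infty}\le C(Bt_0/2)^{-n}\|g\|_n+C_n\|g\|_{n-1},
\]
with $C$ independent of $n$. In \eqref{out} we have $\partial_y=3t_0\partial_x$. The coefficient of $\|g\|_n$ therefore becomes $C(6/B)^n\le C2^{-n}$.
\end{proof}

\begin{lemma}\label{lower}
There are $K$ and $\omega$ such that $\|\cA^k\chi\|_0\ge\sigma^k$ for all $k\ge0$.
\end{lemma}

\begin{proof}
The rays of both signals preserve the plane $\Pi=\{(t,z\one)\}$, so \eqref{sys} restricts to $\Pi$. For $k=0,1$, let $\gamma_k$ solve
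\[
(\partial_t+\nabla\Phi_{(k,k)}\cdot\nabla)\gamma_k=-\mu V_0,\qquad \gamma_k|_{t=2t_k}=0.
\]
These functions depend on $K$ but not on $\omega$.

On $\Pi$, the two pumps overlap where $(t,z)\in\cT_1\cap\cT_0$. The first two components of $y_{(1,0)}$ there are $(y_1,y_0)$, and by \eqref{cross} they are coordinates on this set. The only effect of $\omega$ on these two pumps is to add $\omega(y_1,y_0)$ to $\vartheta_{(1,0)}$. Hence, for any $K$, we can choose $\omega$ so that
\[
\vartheta_{(1,0)}+\vartheta_{(0,1)}=\gamma_0+\gamma_1+\mu\pi/2
\]
on the overlap in $\Pi$. The functions $\zeta_k=e^{-i\gamma_k}b_k$ then satisfy
\[
\cD_0\zeta_0=|\Gamma_0|\,\overline{\zeta_1},\qquad \cD_1\zeta_1=|\Gamma_0|\,\overline{\zeta_0}\qquad\text{on }\Pi.
\]

Suppose that $g(y\one)\ge0$ for all $y$. All terms of the Picard series for this system are then nonnegative. So $(\cA g)(y\one)\ge0$, and $\zeta_1$ is at least the freely transported datum.

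Where $y_0,y_1\in Y'$, we have $|\Gamma_0|\ge cK^{p-1}$. Along a ray of $\cT_0$, the label $y_1$ sweeps through all of $Y$ at a bounded speed. Integration along this ray gives
\[
\min_{y\in Y'}(\cA g)(y\one)\ge c_0K^{p-1}\min_{y\in Y'}g(y\one),
\]
where $c_0>0$ is independent of $K$. Choose $K$ with $c_0K^{p-1}\ge\sigma$ and iterate, starting from $g=\chi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{signal}]
By Lemmas \ref{upper} and \ref{lower}, Lemma \ref{spec} applies to $\cA$ and supplies $\Lambda$.

Let $f\in\cF^l$. Solve \eqref{sys} on $I_j$ with zero data, and let $e_j\in X_\infty$ be the resulting profile of $b_j(2t_j)$, normalized as in \eqref{out}. Rescaling to $I_0$ shows that $\|e_j\|_n\lesssim_n\sigma^{-lj}$. The solutions on the intervals $I_j$, with $g=g_{j+1}$ in \eqref{in}, fit together precisely when
\begin{equation}\label{rec}
g_j=\cA g_{j+1}+e_j\qquad(j\ge0).
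\end{equation}

Suppose that \eqref{rec} holds and $\|g_j\|_n\lesssim_n\sigma^{-lj}$ for every $n$. Then $b_j$ vanishes for $t\le t_j/2$. Rescaling gives \eqref{symb} on $I_j$, and also on $I_{j-1}$ if $j\ge1$. At later times we continue $b_j$ by $i\cD_jb_j=f_j$, and \eqref{symb} follows from \eqref{weight}. The pieces join smoothly, because no signal meets a pump near the times $2t_k$. Thus $b\in\cS^l$.

For (i), take $g_j=\sum_{k\ge0}\cA^ke_{j+k}$. Since $\sigma^l>\Lambda$, Lemma \ref{spec}(i) gives convergence and the required bounds. For (ii), take the sequence in Lemma \ref{spec}(ii).
\end{proof}

We fix $K$, $\omega$ and $\Lambda$, and define the integer $l_*\ge1$ by
\begin{equation}\label{lstar}
\sigma^{l_*}\le\Lambda<\sigma^{l_*+1}.
\end{equation}

\section{A priori estimates}\label{s6}

\subsection{Approximate solutions}

\begin{proposition}\label{approx}
There is a constant $K_0$ with the following property. For every integer $N\ge d$ and all sufficiently small $h$, depending on $N$, there are functions $U^\kappa\in C([0,\infty);H^s)$, $\kappa\in[0,1]$, smooth for $t>0$ and supported in $\{x_1\ge0\}$, such that $U^\kappa(0)=[a^0](0)$ and
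\begin{gather}
\|U^\kappa\|_{W^{n_0}}\le K_0\beta^{1/(p-1)},\qquad h^{N-d/2}\|U^\kappa\|_{H^s}\le1,\label{a1}\\
\|P_h(U^\kappa)\|_{Z^{n_0}}+\|P_h(U^\kappa)\|_{H^s}\le\tfrac12\beta(hq)^{2N}.\label{a2}
\end{gather}
The bounds in $W^{n_0}$ and $Z^{n_0}$ hold for every order $n$ with some constants, and $U^\kappa$ is bounded in every $Z^n$. If $\kappa\ne\kappa'$, then
\begin{equation}\label{a3}
\liminf_{j\to\infty}\Lambda^jt_j^{1/(p-1)}\|(U^\kappa-U^{\kappa'})(2t_j)\|_{L^\infty}>0.
\end{equation}
\end{proposition}

\begin{proof}
We look for a formal solution $\sum_{l\ge0}h^l[a^l]$ with $a^l\in\cS^l$. Put $a^{-1}=0$. The term of order $h^{-1}$ vanishes, since $a^0$ has no harmonics. By \eqref{wkb}, the equation of order $h^l$ is
\begin{equation}\label{hier}
\Omega_ma^{l+1}_m=i\cD_ma^l_m+\tfrac12\Delta a^{l-1}_m-\mu\sum_{l_1+\dots+l_p=l}\cN(a^{l_1},\dots,a^{l_p})_m.
\end{equation}
For beams and $l=0$, this is \eqref{lead}.

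Suppose that $a^0,\dots,a^{l-1}$ have been constructed. The harmonic part of the equation of order $h^{l-1}$ determines the harmonic components of $a^l$ by division by $\Omega_m$. By Lemma \ref{calc} they belong to $\cS^l$. The beam part of the equation of order $h^l$ is then a system \eqref{lin} for the beam components of $a^l$, with a known source in $\cF^l$. We solve for the pumps by Proposition \ref{pump}. For the signals there are three cases.

\underline{Case $l<l_*$.} Inductively, all components constructed so far are odd. The source is therefore odd and has no signal components. We set the signals equal to zero, so $a^l$ is odd as well.

\underline{Case $l=l_*$.} The source again has no signal components. We take the signals to be $\kappa b^*$, which belongs to $\cS^{l_*}$ by \eqref{lstar}.

\underline{Case $l>l_*$.} Here $\sigma^l>\Lambda$, and we use Proposition \ref{signal}(i).

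This defines all the $a^l$. They are polynomials in $\kappa$, so their bounds are uniform for $\kappa\in[0,1]$. Also $a^l|_{t=0}=0$ for $l\ge1$.

Choose an integer $L>\max\{l_*,2N+s\}$ with $\sigma^L\ge(AB)^{2N}$, and put
\[
U^\kappa=\sum_{l=0}^Lh^l[a^l].
\]
By \eqref{hier} and Lemma \ref{calc}, $P_h(U^\kappa)$ is a finite sum of terms $h^l[f^l]$ with $l\ge L$ and $f^l\in\cF^L$. Lemma \ref{sum} gives
\begin{gather*}
\|P_h(U^\kappa)\|_{Z^n}+\|P_h(U^\kappa)\|_{H^s}\le C_{n,L}h^{L-s}\beta q^{2N},\\
\|U^\kappa\|_{W^n}\le(C_n+C_{n,L}h)\beta^{1/(p-1)},\qquad
\|U^\kappa\|_{Z^n}+h^s\|U^\kappa\|_{H^s}\le C_{n,L}.
\end{gather*}
Here $C_n$ depends only on $a^0$, so $K_0=C_{n_0}+1$ is independent of $N$. Since $N-d/2>s$ and $L-s>2N$, the bounds \eqref{a1} and \eqref{a2} hold for small $h$.

At time $2t_j$, no other tube meets $\cT_{(j,j)}$. On this tube and at this time,
\[
U^\kappa=\kappa h^{l_*}b_j^*e^{i\Phi_{(j,j)}/h}+O\big(t_j^{-1/(p-1)}\sigma^{-(l_*+1)j}\big).
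\]
Now \eqref{a3} follows from \eqref{size} and \eqref{lstar}.
\end{proof}

\subsection{Estimate of the remainder}

The potential $|U^\kappa|^{p-1}$ is of size $1/t$, which is not integrable. It can, however, amplify an error only by a fixed power of $1/t$.

\begin{proposition}\label{correct}
For every $K_1>0$ there is $N_0\ge d$, independent of $h$, such that the following holds for $N\ge N_0$ and $0<T\le\infty$. Let $U\in C([0,T);H^s)$ be smooth for $t>0$, and suppose that on $(0,T)$
\begin{gather*}
\|U\|_{W^{n_0}}\le K_1\beta^{1/(p-1)},\qquad (hq)^{N-d/2}\|U\|_{H^s}\le1,\\
\|P_h(U)\|_{Z^{n_0}}+\|P_h(U)\|_{H^s}\le\beta(hq)^{2N}.
\end{gather*}
Suppose also that the bounds in $W^{n_0}$ and $Z^{n_0}$ hold for every order $n$ with some constants. Then there is $r\in C([0,T);H^s)$, smooth for $t>0$, with $r(0)=0$, $P_h(U+r)=0$, and
\begin{equation}\label{rbound}
\|r\|_{Z^n}\lesssim_n(hq)^{2N},\qquad \|r\|_{W^n}\lesssim_n(hq)^{2N-d/2}(1+t)^{-d/2}.
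\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the set of $r\in C([0,T);L^2)$ with
\[
\|r(t)\|_{Z^{n_0}}\le(hq)^{2N},\qquad\|r(t)\|_{H^s}\le(hq)^N.
\]
It is complete for the distance $\sup_{t>0}(hq)^{-2N}\|r(t)-\tilde r(t)\|_{L^2}$. Define
\[
\Psi r(t)=-i\int_0^te^{ih(t-t')\Delta/2}\big\{\mu F(U+r)-\mu F(U)-P_h(U)\big\}(t')\,dt'.
\]
Below, $C$ and $C_1$ depend only on $K_1,d,p,s$. For $r\in\mathcal B$, \eqref{p1} gives
\[
\|r\|_{L^\infty}\le C(hq)^{2N-d/2}(1+t)^{-d/2}\le C(hq)^{2N-d/2}\beta^{1/(p-1)}.
\]
In particular, $\|U\|_{H^s}\|r\|_{L^\infty}\le C(hq)^N\beta^{1/(p-1)}$. By \eqref{p2} and \eqref{p3}, the expression in braces is at most $C_1\beta(hq)^{2N}$ in $Z^{n_0}$ and at most $C_1\beta(hq)^N$ in $H^s$. As a function of $r\in\mathcal B$, it is Lipschitz in $L^2$ with constant $C_1\beta$. Since
\[
\int_0^t\beta q^k\,dt'=\frac{q(t)^k}{k},
\]
the map $\Psi$ is a contraction of $\mathcal B$ when $N\ge N_0:=\max\{d,C_1\}$. Its fixed point $r$ satisfies $r(0)=0$ and $P_h(U+r)=0$. It is continuous in $H^s$, because the integrand is integrable in $H^s$.

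For higher regularity, enlarge $C_1$ so that $p(\|U\|_{L^\infty}+\|r\|_{L^\infty})^{p-1}\le C_1\beta$ on $\mathcal B$. Put
\[
Q_{n,k}=\max_{|\alpha|=n}\sup_{t>0}(hq)^{-2N}\|J^\alpha\Psi^k(0)\|_{L^2}.
\]
Let $n>n_0$, and suppose that these quantities are bounded uniformly in $k$ for all orders below $n$. Then \eqref{p4} gives $Q_{n,k+1}\le\frac12Q_{n,k}+C_n$, so they are bounded for order $n$ as well. Letting $k\to\infty$ and using \eqref{p1}, we obtain \eqref{rbound}. Thus $r$ is smooth in $x$, locally uniformly for $t>0$. Smoothness in $t$ follows from the equation.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

Take $K_0$ from Proposition \ref{approx}, and take $N_0$ from Proposition \ref{correct} with $K_1=K_0+1$. Fix an integer $N\ge N_0$ with $(AB)^N>\Lambda$. Then fix $h$ small enough for Proposition \ref{approx}. Proposition \ref{correct}, with $T=\infty$, yields solutions
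\[
u^\kappa=U^\kappa+r^\kappa
\]
of $P_h(u)=0$ with the common datum $u_0=[a^0](0)$. The components of level $j$ of this datum are supported where $|x|\sim A^{-j}$. So $u_0$ has compact support and is smooth outside the origin.

Property (i) follows from \eqref{a1} and \eqref{rbound}. Moreover,
\[
\|u^\kappa(t)\|_{L^p}^p\le\|u^\kappa(t)\|_{L^\infty}^{p-2}\|u^\kappa(t)\|_{L^2}^2\lesssim t^{-(p-2)/(p-1)},
\]
so the nonlinearity is integrable up to $t=0$.

To prove (ii), note that $\|r^\kappa(2t_j)\|_{L^\infty}\lesssim t_j^N=o(\Lambda^{-j})$. By \eqref{a3}, $u^\kappa(2t_j)\ne u^{\kappa'}(2t_j)$ for all large $j$. On compact subintervals of $(0,\infty)$ both solutions are bounded. If they agreed at one positive time, Gronwall's inequality in $L^2$, applied forward and backward, would make them agree at all positive times. This proves (ii).

To prove (iii), fix $T'<\infty$ and $\delta>0$, and write $u=u^\kappa$. Let $\psi\in C_0^\infty(\R^d)$ equal $1$ near the origin. The functions $\psi(x/R)u(\delta,x)$ belong to $C_0^\infty$, and they converge to $u(\delta)$ in $Z^{n_0}\cap H^s$ as $R\to\infty$. Let $u_R$ be the classical solution with this datum at time $\delta$. It exists and remains in the Schwartz class as long as its $L^\infty$ norm stays bounded.

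On $[\delta,T'+\delta]$, the function $u$ is bounded in $W^{n_0}\cap Z^{n_0}\cap H^s$. Apply \eqref{p1}--\eqref{p3} with $U=u$ and $r=u_R-u$. By Gronwall's inequality and continuity, $u_R$ exists on this interval for large $R$ and converges to $u$ in $C([\delta,T'+\delta];H^s)$. Since $u(\cdot+\delta)\to u$ in $C([0,T'];H^s)$ as $\delta\to0$, a diagonal sequence of the translates $u_R(\cdot+\delta)$ gives (iii).

Finally, the functions
\begin{equation}\label{scale}
\lambda^{2/(p-1)}u^\kappa(\lambda^2t,\lambda\sqrt h\,x)
\end{equation}
solve \eqref{nls} and have properties (i)--(iii). For $\lambda\ge1$, the $H^s$ norm of their common datum is $O(\lambda^{s-s_c})$, which tends to zero as $\lambda\to\infty$. \qed

\section{Proof of Theorem \ref{dense}}\label{s8}

Keep $N$, $h$, $U^\kappa$ and $u_0$ as in Section \ref{s7}. Let $\phi\in C_0^\infty$ be supported in $\{x_1<0\}$, and let $v$ be the local Schwartz class solution of $P_h(v)=0$ with $v(0)=\phi$. Choose a smooth function $\zeta(x_1)$ with bounded derivatives of all orders, equal to $1$ for $x_1\ge0$ and to $0$ near $\supp\phi$.

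By the equation, every time derivative of $v$ at $t=0$ is supported in $\supp\phi$. Hence $\zeta v(t)=O(t^k)$ in the Schwartz topology for every $k$. Since $U^\kappa$ is supported in $\{x_1\ge0\}$,
\[
P_h(U^\kappa+v)=P_h(U^\kappa)-\mu\big\{F(U^\kappa+\zeta v)-F(U^\kappa)-F(\zeta v)\big\}.
\]
By \eqref{p2} and \eqref{p3}, the expression in braces is $O(t^k)$ in $Z^n\cap H^s$ for all $k$ and $n$, uniformly in $\kappa$.

We have $\beta\to\infty$ and $q\to0$ as $t\to0$. Therefore $U^\kappa+v$ satisfies the hypotheses of Proposition \ref{correct}, with $K_1=K_0+1$, on an interval $[0,T)$ independent of $\kappa$. We obtain solutions $U^\kappa+v+r^\kappa$ with the common datum $u_0+\phi$. Properties (i)--(iii) follow on $[0,T)$ exactly as in Section \ref{s7}.

The class of admissible $\phi$ is invariant under the rescaling \eqref{scale}. So the conclusion holds for \eqref{nls} with every datum of the form
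\[
\phi(x)+\lambda^{2/(p-1)}u_0(\lambda\sqrt h\,x),\qquad \phi\in C_0^\infty(\{x_1<0\}),\quad\lambda\ge1.
\]
These data converge to $\phi$ in $H^s$ as $\lambda\to\infty$. Every function in $C_0^\infty(\R^d)$ is a translate of such a $\phi$, and $C_0^\infty(\R^d)$ is dense in $H^s$. The theorem follows. \qed

\end{document}
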